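\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\JJ}{{\bf J}}
\newcommand{\R}{\mathbb R}
\newcommand{\Mod}{{\rm Mod}^*(S)}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\epsilon}

\title{Isometries of the pressure metric on quasifuchsian space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every isometry of the pressure metric on the quasifuchsian space of a closed surface is an extended mapping class, possibly followed by complex conjugation. This confirms a conjecture of Bridgeman and Canary, with no smoothness assumption on the isometry. As a first extension, we obtain the same conclusion for local isometries defined on any connected open set which contains a Fuchsian group. As a second, we determine the isometry group of the pressure metric on the space of globally hyperbolic anti-de Sitter $3$-manifolds.
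\end{abstract}
\maketitle

\section{Introduction}

We show that the only isometries of the pressure metric on quasifuchsian space are those produced by changing the marking and by conjugating a representation by $z\mapsto\bar z$. Bridgeman and Canary \cite{BC} reached this conclusion for smooth maps which preserve the renormalized pressure intersection, and conjectured it for isometries of the pressure metric. The metric remembers only the Hessian of the intersection along the diagonal, and at a Fuchsian group this Hessian vanishes in half of the directions.

Our proof exploits this degeneracy. Near the Fuchsian locus, the pressure form is pulled back from a Riemannian manifold of larger dimension by a map which squares the bending coordinate. The Fuchsian locus is curved in the larger manifold, and a positivity property of holomorphic quadratic differentials shows that its second fundamental form determines each bending vector up to sign. The argument is local, and it also applies to anti-de Sitter $3$-manifolds.

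\subsection{Isometries of the pressure metric}
Throughout, $S$ is a closed, connected, orientable surface of genus at least two. Let $QF(S)$ be the space of conjugacy classes of quasifuchsian representations of $\pi_1(S)$ into ${\rm PSL}(2,\mathbb C)$, and let $F(S)$ be the Fuchsian locus, which is a copy of Teichm\"uller space. Write $\ell_\gamma(\rho)$ for the translation length of $\rho(\gamma)$, $R_T(\rho)$ for the set of non-trivial conjugacy classes with $\ell_\gamma(\rho)\le T$, and $h(\rho)$ for the exponential growth rate of $\#R_T(\rho)$. The {\em renormalized pressure intersection} is
$$\JJ(\rho,\sigma)=\frac{h(\sigma)}{h(\rho)}\lim_{T\to\infty}\frac{1}{\#R_T(\rho)}\sum_{[\gamma]\in R_T(\rho)}\frac{\ell_\gamma(\sigma)}{\ell_\gamma(\rho)},$$
and the {\em pressure form} $G$ at $\rho$ is the Hessian of $\JJ(\rho,\cdot)$ at $\rho$. This form is real analytic and non-negative. It is positive definite off $F(S)$, it restricts on $F(S)$ to a positive constant multiple of the Weil--Petersson metric, and its null vectors at a Fuchsian point are the pure bending vectors \cite{BT,Bri,BCLS}. The infimum of the $G$-lengths of paths defines the {\em pressure metric} $d$. An {\em isometry} is a bijection of $QF(S)$ which preserves $d$.

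The extended mapping class group $\Mod$ acts isometrically. So does complex conjugation $\tau$, an antiholomorphic involution which commutes with $\Mod$ and has fixed set $F(S)$.

\begin{theorem}\label{main}
Every isometry of the pressure metric on $QF(S)$ has the form $g$ or $g\circ\tau$ for some $g\in\Mod$.
\end{theorem}

The isometry group is therefore $\Mod\times\mathbb Z_2$, except that in genus two one must divide by the hyperelliptic involution.

\medskip\noindent
{\bf Historical remarks:}
Royden \cite{Roy} showed that the isometries of the Teichm\"uller metric are extended mapping classes, and Earle and Kra \cite{EK} gave a local version. Masur and Wolf \cite{MW} proved the corresponding global theorem for the Weil--Petersson metric. Wolpert \cite{Wol86} identified the Hessian of the length of a random geodesic with a multiple of the Weil--Petersson metric, and McMullen \cite{McM} expressed it in terms of pressure. Bridgeman and Taylor \cite{BT} extended this Hessian to $QF(S)$, Bridgeman \cite{Bri} found its null vectors, and Bridgeman, Canary, Labourie and Sambarino \cite{BCLS} developed the construction for Anosov representations.

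The closest earlier result is \cite[Thm. 1.3]{BC}. Its proof observes that a smooth immersion preserving $G$ must preserve $F(S)$, where the theorem of Masur and Wolf applies. It then uses the values of $\JJ$ at distant pairs of points to recover the simple marked length spectrum up to scale. We also begin by restricting to $F(S)$, but the second step has no analogue for the metric.

\subsection{Local rigidity}
We first characterize the Fuchsian locus in purely metric terms.

\begin{theorem}\label{singular}
A point of $(QF(S),d)$ has a neighborhood isometric to an open subset of a smooth Riemannian manifold if and only if it is not Fuchsian.
\end{theorem}

If $U\subset QF(S)$ is open, we call $f:U\to QF(S)$ a {\em local isometry} if each point of $U$ has a neighborhood on which $f$ preserves $d$.

\begin{theorem}\label{local}
If $U\subset QF(S)$ is a connected open set which meets $F(S)$, then every local isometry $f:U\to QF(S)$ is the restriction of $g$ or $g\circ\tau$ for some $g\in\Mod$.
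\end{theorem}

In particular, every distance-preserving self-map of $QF(S)$ is onto. A smooth immersion which preserves $\JJ$ preserves $G$, and one which preserves $G$ is a local isometry. So Theorem \ref{local} contains both \cite[Thm. 1.3]{BC} and the form of the conjecture which concerns symmetries of the tensor $G$.

\subsection{Anti-de Sitter manifolds}
Mess \cite{Mess} identified the space $GH(S)$ of maximal globally hyperbolic anti-de Sitter structures on $S\times\R$ with $F(S)\times F(S)$. The length functions
$$\ell_\gamma(Y,Y')=\tfrac12\big(\ell_\gamma(Y)+\ell_\gamma(Y')\big)$$
define $\JJ$, $G$ and $d$ on $GH(S)$ as above. This pressure form was studied by Tamburelli \cite{Tam}. The group $\Mod$ acts diagonally, and $\tau$ now denotes the exchange of the two factors.

\begin{theorem}\label{ads}
The isometry group of the pressure metric on $GH(S)$ is generated by $\Mod$ and $\tau$. Moreover, Theorems \ref{singular} and \ref{local} hold for $GH(S)$, with the diagonal in place of $F(S)$.
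\end{theorem}

Bridgeman, Canary and Sambarino \cite[Problem 1]{BCS} ask whether the mapping class group has finite index in the isometry group of a higher Teichm\"uller space with its pressure metric. Theorem \ref{ads} answers this for the space $GH(S)$ of maximal representations into ${\rm SO}_0(2,2)$. Our method needs a degenerate locus, so it does not address their question for the Riemannian pressure metrics on ${\rm PSL}(n,\R)$-Hitchin components.

\medskip\noindent
{\bf Outline of paper:} Section \ref{unfold} constructs the larger Riemannian manifold, and Section \ref{sff} studies the second fundamental form of the Fuchsian locus in it. In Section \ref{rigidity} we read this form off from pressure distances, prove Theorem \ref{singular}, and analyze isometries which fix the Fuchsian locus. Theorems \ref{main} and \ref{local} are proved in Section \ref{proofs}, and Theorem \ref{ads} in Section \ref{adssection}.

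\section{Unfolding the pressure form}\label{unfold}

In this section we show that, near a Fuchsian point, the pressure form becomes Riemannian when it is written in terms of the square of the bending coordinate.

Fix $X\in F(S)$, regarded also as a hyperbolic surface, and let $V$ be the real vector space $T_XF(S)$. The Weil--Petersson exponential map gives a real analytic chart for $F(S)$ near $X$. It extends to a holomorphic chart for $QF(S)$, defined near $0$ in the complexification of $V$. We write points of this chart as pairs $(x,y)\in V\times V$ of real and imaginary parts. Then $F(S)=\{y=0\}$ and $\tau(x,y)=(x,-y)$.

Let $S^2V$ be the space of symmetric tensors, and put $a\cdot b=\frac12(a\otimes b+b\otimes a)$. We regard the Weil--Petersson Hessian $\Hess u$ of a function $u$ at $X$ as a linear function on $S^2V$. The function $\ell_\gamma$ is the real part of the complex length, which is holomorphic and is real on $F(S)$. Hence
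\begin{equation}\label{CR}
\ell_\gamma(0,y)=\ell_\gamma(X)-\tfrac12\Hess\ell_\gamma(y\cdot y)+O(|y|^4).
\end{equation}
Define
$$W=V\oplus S^2V\qquad\textrm{and}\qquad \pi:V\times V\to W,\quad \pi(x,y)=(x,y\cdot y).$$
The map $\pi$ is proper, its non-empty fibers are the orbits of $\tau$, and it is an immersion where $y\ne0$.

\begin{prop}\label{unfolding}
There is a real analytic Riemannian metric $\hat G$ on a neighborhood of $0$ in $W$ such that $G=\pi^*\hat G$ near $X$.
\end{prop}

The metric $\hat G$ will itself be a pressure form. Its non-degeneracy will follow from a lemma which rules out second order relations between length functions.

\subsection{Thermodynamic formalism}
Let $N=T^1X$, with geodesic flow $\Phi_s$ and Liouville probability measure $m$. For a function $u$ on $N$, write $u[s]=u\circ\Phi_s$. The {\em periods} of $u$ are its integrals $\int_\gamma u$ over closed orbits. We use the following facts from \cite[Secs. 3 and 6]{BCLS}; see also \cite{PP}.

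\begin{enumerate}
\item The pressure $P$ is a real analytic function on each space of H\"older functions on $N$. It depends only on periods, $P(u+c)=P(u)+c$ for constants $c$, and $P(-1)=0$. If $r$ is positive, then the growth rate $h(r)$ of its periods is the unique solution of $P(-h(r)r)=0$, and it is analytic in $r$.
\item For an analytic family $r$ of positive H\"older functions, put $\omega=h(r)r$. The Hessian of the renormalized intersection of the periods of $r$ is the form
\begin{equation}\label{pform}
(v,v')\longmapsto\frac{D^2P_{-\omega}(\partial_v\omega,\partial_{v'}\omega)}{DP_{-\omega}(\omega)},
\end{equation}
called the pressure form of the family. It is non-negative, and $v$ is null if and only if all periods of $\partial_v\omega$ vanish.
\item Near any point of $QF(S)$ there is an analytic family $\rho\mapsto r_\rho$ of positive H\"older functions with periods $\ell_\gamma(\rho)$.
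\end{enumerate}

For $k=2,3$, let $P_k=D^kP_{-1}$, extended complex multilinearly. By (1), $P_k$ depends only on the periods of its arguments, and it vanishes if one argument is constant. If the H\"older functions $u_j$ have mean zero with respect to $m$, then
\begin{equation}\label{cumulant}
P_k(u_1,\dots,u_k)=\lim_{T\to\infty}\frac1T\int_{[0,T]^k}\Big(\int_Nu_1[s_1]\cdots u_k[s_k]\,dm\Big)ds_1\cdots ds_k.
\end{equation}
For $k=2$ this is the usual variance formula. For $k=3$ it is the polarization of Dai's formula \cite[Prop. 3.4]{Dai} for the third derivative of $t\mapsto P(-1+tu)$.

\subsection{Relations between length functions}
We record two expansions, valid near any point of $F(S)$. Suppose that $\alpha,\beta\in\pi_1(S)$ do not commute. Lift them locally to ${\rm SL}(2,\R)$, with $\alpha={\rm diag}(e^{\ell_\alpha/2},e^{-\ell_\alpha/2})$ and $\beta=(b_{jk})$. No $b_{jk}$ vanishes, since $\beta$ takes no fixed point of $\alpha$ to a fixed point of $\alpha$. Solving for the largest eigenvalue of $\alpha^k\beta$, as in \cite[Lemma 2.2]{BC}, gives for large $k$
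\begin{equation}\label{twist}
\ell_{\alpha^k\beta}=k\ell_\alpha+\log b_{11}^2+\theta e^{-k\ell_\alpha}+e^{-2k\ell_\alpha}\,\Theta(\,\cdot\,,e^{-k\ell_\alpha}),\qquad \theta=\frac{2b_{12}b_{21}}{b_{11}^2}\neq0.
\end{equation}
Here $\Theta(x,q)$ is analytic near $q=0$ and independent of $k$, so the expansion may be differentiated.

Next, the trace of $\alpha^k\beta^k$ is a combination of the four functions $e^{k(\pm\ell_\alpha\pm\ell_\beta)/2}$, with analytic coefficients independent of $k$. The leading coefficient is non-zero because $\alpha$ and $\beta$ have no common fixed point. Therefore
\begin{equation}\label{sum}
\tfrac1k\,\ell_{\alpha^k\beta^k}\longrightarrow\ell_\alpha+\ell_\beta\quad\textrm{locally in }C^1.
\end{equation}

\begin{lemma}\label{norelation}
Let $\xi\in S^2V$, $v\in V$ and $c\in\R$. If
$$\Hess\ell_\gamma(\xi)+d\ell_\gamma(v)=c\,\ell_\gamma(X)$$
for all non-trivial $\gamma\in\pi_1(S)$, then $\xi=0$ and $v=0$.
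\end{lemma}

\begin{proof}
Suppose first that $\xi=0$. Since $h=1$ on $F(S)$, we have $G(v,v)=P_2(c,c)=0$, so $v=0$. In particular, the differentials $d\ell_\gamma$ span $V^*$.

In general, regard $\xi$ as a bilinear form on $V^*$, and put $\mathcal Du=\Hess u(\xi)+du(v)-c\,u(X)$. Applying $\mathcal D$ to (\ref{twist}) gives
$$0=\mathcal D(\log b_{11}^2)+e^{-k\ell_\alpha}\big(k^2\theta\,\xi(d\ell_\alpha,d\ell_\alpha)+O(k)\big).$$
Letting $k\to\infty$ shows first that the constant term vanishes, and then that $\xi(d\ell_\alpha,d\ell_\alpha)=0$. This holds for every non-trivial $\alpha$. Apply it to $\alpha^k\beta^k$ and use (\ref{sum}) to obtain $\xi(d\ell_\alpha,d\ell_\beta)=0$ whenever $\alpha$ and $\beta$ do not commute. If they commute, then $d\ell_\alpha$ and $d\ell_\beta$ are proportional, and the same equation holds. Hence $\xi=0$, and so $v=0$.
\end{proof}

\subsection{Assembly}\label{assembly}
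{\em Proof of Proposition \ref{unfolding}:}
Choose a family $r_\rho$ near $X$ as in (3), and replace it by $\frac12(r_\rho+r_{\tau(\rho)})+1-r_X$. This does not change periods. The new family equals $1$ at $X$, is positive near $X$, and is even in $y$.

Choose a basis of $V$ and expand $r$ in an absolutely convergent power series. Each monomial of even degree in $y$ can be written as a monomial in the products $y_jy_k$. Making such a choice for each monomial produces a power series $\hat r$ on $W$, absolutely convergent near $0$, with $r=\hat r\circ\pi$. Let $\hat G$ be the pressure form of $\hat r$. Then $G=\pi^*\hat G$.

By (\ref{CR}) and linearity, the derivative of $\hat r$ at $0$ in the direction $\zeta=(v,\xi)$ satisfies
\begin{equation}\label{periods}
\int_\gamma\partial_\zeta\hat r=d\ell_\gamma(v)-\tfrac12\Hess\ell_\gamma(\xi).
\end{equation}
If $\zeta$ is null, then by (2) the right side equals $-(\partial_\zeta h)\,\ell_\gamma(X)$ for every $\gamma$. Lemma \ref{norelation} gives $\zeta=0$. So $\hat G$ is positive definite at $0$, and hence near $0$.
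\qed

\section{The second fundamental form of the Fuchsian locus}\label{sff}

Write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the inner product and norm defined by $\hat G$ at $0$. For $\phi\in V$, let $\kappa(\phi)\in W$ be the covariant acceleration at $t=0$ of the line $t\mapsto t\phi$ in $(W,\hat G)$. This line is a geodesic of the submanifold $V$, so $\kappa(\phi)$ is orthogonal to $V$. Thus $\kappa$ is the second fundamental form of the Fuchsian locus at $X$. The following proposition is the main step in the paper.

\begin{prop}\label{key}
If $\psi,\chi\in V$ and $\psi\neq\pm\chi$, then there exists $\phi\in V$ such that
$$\langle\kappa(\phi),\psi\cdot\psi-\chi\cdot\chi\rangle\ne0.$$
\end{prop}

We deduce it from three lemmas. The first expresses $\kappa$ in terms of correlations of quadratic differentials along the geodesic flow. The second shows that most terms vanish, and the third shows that the remaining terms all have the same sign.

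\subsection{A formula for the second fundamental form}
Identify $V$ with the space of holomorphic quadratic differentials on $X$, so that $\phi$ corresponds to the variation $2\re\phi$ of the hyperbolic metric. From now on $i\phi$ refers to the complex structure of this space. We regard $\phi$ as the function $v\mapsto\phi(v,v)$ on $N$. For a smooth function $u$ on $N$, set
$$\mathcal Ru=\frac12\int_\R e^{-|t|}u[t]\,dt.$$
This function is H\"older of every exponent less than one, and along each closed geodesic it is the periodic solution of $U-U''=u$. The first variation formula and Wolf's formula for the Weil--Petersson Hessian \cite[Thm. 1.1]{Wolf} state that
\begin{equation}\label{wolf}
d\ell_\gamma(\phi)=\int_\gamma\re\phi\qquad\textrm{and}\qquad\Hess\ell_\gamma(\phi\cdot\phi)=\int_\gamma H(\phi),
\end{equation}
where
$$H(\phi)=-2(\Delta-2)^{-1}|\phi|^2+(\im\phi)\,\mathcal R(\im\phi).$$
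In the first term, $|\phi|^2$ is the pointwise squared modulus and $\Delta$ is the Laplacian of $X$. We only need that this term is a smooth function on $X$ which is unchanged when $\phi$ is multiplied by a unit complex number.

\begin{lemma}\label{formula}
For all $\phi,\psi\in V$,
$$\langle\kappa(\phi),\psi\cdot\psi\rangle=-\tfrac12P_2\big(H(\phi),H(\psi)\big)+\tfrac14P_3\big(\re\phi,\re\phi,H(\psi)\big).$$
\end{lemma}

\begin{proof}
Put $\omega=h(\hat r)\hat r$, and let subscripts denote derivatives at $0$ along constant vector fields on $W$. We have $\omega(0)=1$. Differentiating $P(-\omega)=0$ gives $DP_{-1}(\omega_c)=0$. So the denominator in (\ref{pform}) equals $1$ at $0$, and its derivative $-P_2(\omega_c,1)+DP_{-1}(\omega_c)$ vanishes. Hence
$$\partial_c\big(\hat G(a,b)\big)=P_2(\omega_{ac},\omega_b)+P_2(\omega_a,\omega_{bc})-P_3(\omega_a,\omega_b,\omega_c).$$
For $\xi=\psi\cdot\psi$, the formula for the Levi-Civita connection gives
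$$\langle\kappa(\phi),\xi\rangle=\partial_\phi\big(\hat G(\phi,\xi)\big)-\tfrac12\partial_\xi\big(\hat G(\phi,\phi)\big)=P_2(\omega_{\phi\phi},\omega_\xi)-\tfrac12P_3(\omega_\phi,\omega_\phi,\omega_\xi).$$
Since $h=1$ on $V$, formula (\ref{wolf}) shows that $\omega_\phi$ and $\omega_{\phi\phi}$ have the same periods as $\re\phi$ and $H(\phi)$. By (\ref{periods}), $\omega_\xi$ has the same periods as $-\frac12H(\psi)$ plus a constant. The lemma follows.
\end{proof}

\subsection{Correlations which vanish}
We average over rotations of the fibers of $N$, as in the work of Labourie and Wentworth \cite{LW} and Dai \cite{Dai}. Put $Q(\phi)=\phi\,\mathcal R\phi$.

\begin{lemma}\label{vanish}
For all $\phi,\psi\in V$, the functions $\phi$ and $Q(\phi)$ have mean zero, and
$$\langle\kappa(\phi)-\kappa(i\phi),\psi\cdot\psi\rangle=-\tfrac1{16}\re\Big(2P_2\big(Q(\phi),\overline{Q(\psi)}\big)+P_3\big(\phi,\phi,\overline{Q(\psi)}\big)\Big).$$
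\end{lemma}

\begin{proof}
Parametrize a fiber of $N$ by the angle $\vartheta$. Work in the disk model centered at its base point, and write $\phi=\varphi(z)dz^2$. On this fiber, $\phi[s]$ is a constant multiple of $e^{2i\vartheta}\varphi(e^{i\vartheta}\tanh(s/2))$. So it only has Fourier modes $e^{ik\vartheta}$ with $k\ge2$. In particular, $\phi$ and $Q(\phi)$ have mean zero.

Let $u$ be a continuous function on $X$. We claim that $\phi[s_1]\phi[s_2]$ has integral zero against each of
\begin{equation}\label{three}
u[s_3],\qquad\psi[s_3]\psi[s_4],\qquad\overline{\psi[s_3]}\,\psi[s_4].
\end{equation}
Since $m$ is invariant under the flow, we may assume that $s_3=0$. On each fiber, $u$ is constant and $\bar\psi$ is a multiple of $e^{-2i\vartheta}$. In all three cases the product only has modes $k\ge4$, which proves the claim.

The function
$$E=H(\psi)+\tfrac14\overline{Q(\psi)}=-2(\Delta-2)^{-1}|\psi|^2-\tfrac14\psi\mathcal R\psi+\tfrac14\big(\psi\mathcal R\bar\psi+\bar\psi\mathcal R\psi\big)$$
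is an absolutely convergent superposition of functions of the types (\ref{three}). So is $E$ minus its mean. By the claim and (\ref{cumulant}),
$$P_2(Q(\phi),E)=P_3(\phi,\phi,E)=0.$$

Finally, $H(\phi)-H(i\phi)=-\re Q(\phi)$. Since $H(\psi)$ is real, we also have
$$P_3(\re\phi,\re\phi,H(\psi))-P_3(\im\phi,\im\phi,H(\psi))=\re P_3(\phi,\phi,H(\psi)).$$
Lemma \ref{formula} therefore gives
$$\langle\kappa(\phi)-\kappa(i\phi),\psi\cdot\psi\rangle=\tfrac14\re\Big(2P_2\big(Q(\phi),H(\psi)\big)+P_3\big(\phi,\phi,H(\psi)\big)\Big),$$
and we substitute $H(\psi)=E-\frac14\overline{Q(\psi)}$.
\end{proof}

\subsection{Correlations which are positive}
The next lemma uses the M\"obius invariance of four-point correlations of holomorphic differentials, which also underlies the bootstrap method of Kravchuk, Maz\'a\v c and Pal \cite{KMP}. As in reflection positivity arguments, we move the four points to a position where the correlation is a squared norm.

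\begin{lemma}\label{positive}
Let $\psi,\chi\in V$, and put $B(s,t)=\psi[s]\psi[t]-\chi[s]\chi[t]$. Then, for all real $s_1,\dots,s_4$, the number
$$K(s_1,s_2,s_3,s_4)=\int_NB(s_1,s_2)\overline{B(s_3,s_4)}\,dm$$
is real and non-negative.
\end{lemma}

\begin{proof}
Use the upper half-plane model. Identify $N$ with $\Gamma\backslash{\rm PSL}(2,\R)$ by letting $g$ correspond to the image under $g$ of the upward unit vector at $i$. Lift $\psi$ to the upper half-plane and write $g^*\psi=\psi^g(z)dz^2$. Then $\psi[s](\Gamma g)=-e^{2s}\psi^g(ie^s)$. Put
$$B^g(z,w)=\psi^g(z)\psi^g(w)-\chi^g(z)\chi^g(w),$$
and define, for $\im z_1,\im z_2>0>\im z_3,\im z_4$, the holomorphic function
$$\mathcal K(z_1,z_2,z_3,z_4)=(z_1-z_2)^4(z_3-z_4)^4\int_NB^g(z_1,z_2)\,\overline{B^g(\bar z_3,\bar z_4)}\,dm(g).$$
For $A\in{\rm PSL}(2,\R)$ we have
$$(z-w)^4B^{gA}(z,w)=(Az-Aw)^4B^g(Az,Aw).$$
Since $m$ is invariant under right translation, $\mathcal K$ is invariant under the diagonal action of ${\rm PSL}(2,\R)$. Differentiating, we find that $\sum_jz_j^p\,\partial\mathcal K/\partial z_j=0$ for $p=0,1,2$.

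Now consider
$$k(t_1,t_2,t_3,t_4)=\mathcal K(it_1,it_2,it_3,it_4)\quad\textrm{on the region}\quad t_1>t_2>0>t_3>t_4.$$
It satisfies $\sum_jt_j^p\,\partial k/\partial t_j=0$ for $p=0,1,2$. So $k$ is constant along the flows $t_j\mapsto t_j/(1+ct_j)$ and $t_j\mapsto t_j+c$, as long as they stay in the region.

The first flow stays in the region for $-1/t_1<c<-1/t_4$. At the left end of this interval the first coordinate tends to $+\infty$, at the right end the fourth tends to $-\infty$, and in each case the other coordinates remain bounded. By the intermediate value theorem, we can move any point to one with $t_1+t_4=t_2+t_3$. Translation by $-(t_2+t_3)/2$ stays in the region and leads to a point with $t_3=-t_2$ and $t_4=-t_1$. Since $B^g$ is symmetric, the value of $k$ at such a point is
$$(t_1-t_2)^8\int_N|B^g(it_1,it_2)|^2\,dm(g)\ge0.$$
Hence $k\geq0$ throughout the region.

If $s_1>s_2$ and $s_4>s_3$, then $K(s_1,s_2,s_3,s_4)$ is a positive multiple of $k(e^{s_1},e^{s_2},-e^{s_3},-e^{s_4})$. The remaining cases follow from the symmetry of $B$ and continuity.
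\end{proof}

\subsection{Assembly}
{\em Proof of Proposition \ref{key}:}
Let $\xi=\psi\cdot\psi-\chi\cdot\chi$ and $q=Q(\psi)-Q(\chi)$. In the notation of Lemma \ref{positive},
$$q[s]=\frac12\int_\R e^{-|t|}B(s,s+t)\,dt.$$
Lemma \ref{vanish} gives
\begin{multline*}
\big\langle\kappa(\psi)-\kappa(i\psi)-\kappa(\chi)+\kappa(i\chi),\,\xi\big\rangle\\
=-\tfrac1{16}\re\Big(2P_2(q,\bar q)+P_3(\psi,\psi,\bar q)-P_3(\chi,\chi,\bar q)\Big).
\end{multline*}
By (\ref{cumulant}) and Lemma \ref{positive},
$$P_3(\psi,\psi,\bar q)-P_3(\chi,\chi,\bar q)=\lim_{T\to\infty}\frac1{2T}\int_{[0,T]^3}\int_\R e^{-|t|}K(s_1,s_2,s_3,s_3+t)\,dt\,ds_1ds_2ds_3\ge0.$$
The function
$$C(s)=\int_Nq[s]\,\bar q\,dm=\frac14\iint_{\R^2}e^{-|t|-|t'|}K(s,s+t,0,t')\,dt\,dt'$$
is continuous and non-negative. Since $\psi\ne\pm\chi$, we have $K(0,0,0,0)=\int_N|\psi^2-\chi^2|^2dm>0$, so $C(0)>0$. Therefore
$$P_2(q,\bar q)=\lim_{T\to\infty}\int_{-T}^T\Big(1-\frac{|s|}T\Big)C(s)\,ds>0.$$
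It follows that $\langle\kappa(\phi),\xi\rangle\neq0$ for at least one $\phi\in\{\psi,i\psi,\chi,i\chi\}$.
\qed

\medskip\noindent
{\bf Remark:} The vanishing of the integrals against (\ref{three}) also shows that $\langle\psi\cdot\psi,\chi\cdot\chi\rangle$ is unchanged when $\psi$ and $\chi$ are multiplied by the same unit complex number. So to leading order the pressure metric has a circle of symmetries in the bending directions. The second fundamental form reduces this circle to $\{\pm1\}$.

\section{Rigidity along the Fuchsian locus}\label{rigidity}

We now show that $\kappa$ can be read off from distances to Fuchsian points. This allows us to work with isometries which are not assumed to be differentiable along $F(S)$.

\subsection{Distances to Fuchsian points}
Let $\hat d$ be the distance function of $\hat G$ on a small convex ball about $0$, and let $d_F$ be the Riemannian distance of $G|_{F(S)}$. We have $d\le d_F$ on $F(S)$. For $p$ and $p'$ close enough to $X$,
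\begin{equation}\label{lower}
d(p,p')\ge\hat d(\pi(p),\pi(p')).
\end{equation}
Indeed, $\pi$ preserves the length of a path which stays in the preimage of the ball, and a path which leaves this preimage has length bounded below.

In the other direction, suppose that $p=(x,y)$ and that $p'=(x',0)$ is Fuchsian. The smooth path $t\mapsto(x'+t^2(x-x'),ty)$, $0\le t\le1$, projects to the straight segment from $\pi(p')$ to $\pi(p)$. Hence
\begin{equation}\label{upper}
d(p,p')\le\textrm{the $\hat G$-length of the segment }[\pi(p'),\pi(p)].
\end{equation}
These estimates, and the positivity of $G$ off $F(S)$, show that $d$ is a metric which induces the manifold topology. Near a non-Fuchsian point it is the Riemannian distance of $G$.

By (\ref{lower}), the ratio $d(p,p')/d_F(p,p')$ tends to $1$ as distinct Fuchsian points $p,p'$ tend to $X$. Since $X$ was arbitrary,
\begin{equation}\label{lengths}
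\textrm{every path in $F(S)$ has the same length for $d$ as for $d_F$.}
\end{equation}

Let $\exp$ be the exponential map of $\hat G$ at $0$, and put $\nu(p)=\exp^{-1}(\pi(p))$. Then
\begin{equation}\label{nu}
\nu(p)=\pi(p)+O(|\pi(p)|^2)\qquad\textrm{and}\qquad|\nu(p)|\le d(X,p).
\end{equation}
We write $t\phi$ for the Fuchsian point $(t\phi,0)$.

\begin{lemma}\label{expansion}
As $\eps\to0$, uniformly for $d(X,p)\le\eps$, $|t|\le\eps$ and unit vectors $\phi\in V$,
$$d(p,t\phi)^2=|\nu(p)|^2-2t\langle\nu(p),\phi\rangle+t^2-t^2\langle\nu(p),\kappa(\phi)\rangle+O(\eps^4).$$
\end{lemma}

\begin{proof}
In normal coordinates, on a ball of radius $O(\eps)$, the metric $\hat G$ is Euclidean up to a factor $1+O(\eps^2)$. So (\ref{lower}) gives
$$d(p,t\phi)^2\ge|\nu(p)-\nu(t\phi)|^2-O(\eps^4).$$
Let $c:[0,1]\to W$ be the image under $\exp^{-1}$ of the affinely parametrized segment from $t\phi$ to $\pi(p)$. Then $\ddot c=O(\eps^2)$, so $\dot c=c(1)-c(0)+e$, where $e=O(\eps^2)$ and $\int_0^1e=0$. Thus $\int_0^1|\dot c|^2=|c(1)-c(0)|^2+O(\eps^4)$. By (\ref{upper}) and the Cauchy--Schwarz inequality, we conclude that
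$$d(p,t\phi)^2=|\nu(p)-\nu(t\phi)|^2+O(\eps^4).$$
Now substitute $\nu(t\phi)=t\phi+\frac12t^2\kappa(\phi)+O(t^3)$ and use $\langle\phi,\kappa(\phi)\rangle=0$.
\end{proof}

\subsection{Fuchsian points are singular}
{\em Proof of Theorem \ref{singular}:}
We have seen that $d$ is Riemannian near each non-Fuchsian point. Suppose that some neighborhood of $X\in F(S)$ is isometric to an open subset of a smooth Riemannian manifold. We may then identify a small $d$-ball $Z$ about $X$ with a strongly convex Riemannian ball.

The isometry $\tau$ preserves $Z$. Two Fuchsian points of $Z$ are joined by a unique minimizing geodesic, which must be fixed pointwise by $\tau$ and so lies in $F(S)$. By (\ref{lengths}), $d=d_F$ on $Z\cap F(S)$. So for each unit vector $\phi\in V$, the path $t\mapsto t\phi$ is a unit speed geodesic of $Z$ for small $t$. Working in normal coordinates for $Z$, we see that
$$d(p,\eps\phi)^2+d(p,-\eps\phi)^2-2d(p,X)^2-2\eps^2=O(\eps^4)$$
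whenever $d(X,p)\le\eps$.

Choose $\psi\in V$ with $|\psi\cdot\psi|=\frac12$, and let $p=(0,\sqrt\eps\,\psi)$. By (\ref{upper}), $d(X,p)\le\eps$ for small $\eps$. By Lemma \ref{expansion} and (\ref{nu}), the left side above is
$$-2\eps^3\langle\psi\cdot\psi,\kappa(\phi)\rangle+O(\eps^4).$$
Hence $\langle\psi\cdot\psi,\kappa(\phi)\rangle=0$ for all $\phi$. This contradicts Proposition \ref{key} with $\chi=0$.
\qed

\subsection{Isometries which fix the Fuchsian locus}
We first show that distances to Fuchsian points locate a point, up to $\tau$, with a quadratic error.

\begin{lemma}\label{locate}
There is a constant $C$ such that the following holds for all small $\eps$. If $d(X,p)\le\eps$, and $d(p,Y)=d(p',Y)$ for all $Y\in F(S)$ with $d(X,Y)\le\eps$, then
$$|\pi(p)-\pi(p')|\le C\eps^2.$$
\end{lemma}

\begin{proof}
Define a seminorm on $W$ by
$$\Lambda(\zeta)=\max_{\phi\in V,\ |\phi|=1}\big(|\langle\zeta,\phi\rangle|+|\langle\zeta,\kappa(\phi)\rangle|\big).$$
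Taking $Y=X$ shows that $d(X,p')\le\eps$. Apply Lemma \ref{expansion} to $p$ and $p'$ with $t=0,\eps,-\eps$. The first and second differences in $t$ give
$$\langle\nu(p)-\nu(p'),\phi\rangle=O(\eps^3)\qquad\textrm{and}\qquad\langle\nu(p)-\nu(p'),\kappa(\phi)\rangle=O(\eps^2).$$
By (\ref{nu}), $\Lambda(\pi(p)-\pi(p'))=O(\eps^2)$.

The difference $\pi(p)-\pi(p')$ lies in the cone
$$\mathcal C=\{(v,\psi\cdot\psi-\chi\cdot\chi)\mid v,\psi,\chi\in V\}=\{(v,a\cdot b)\mid v,a,b\in V\}.$$
This cone is closed, because $|a\cdot b|$ is comparable to $|a||b|$. Suppose that $(v,\xi)\in\mathcal C$ and $\Lambda(v,\xi)=0$. Since $\kappa(\phi)$ is orthogonal to $V$, we get $\langle\xi,\kappa(\phi)\rangle=0$ for all $\phi$, so $\xi=0$ by Proposition \ref{key}. Then $v=0$ as well. By compactness, $|\zeta|$ is at most a constant times $\Lambda(\zeta)$ for $\zeta\in\mathcal C$, which proves the lemma.
\end{proof}

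The constant in Lemma \ref{locate} is the same for all iterates of an isometry. This lets us remove the error by the classical averaging argument of Cartan and Bochner. We use the theorem of Myers and Steenrod \cite{MS} that a locally distance-preserving map between Riemannian manifolds of equal dimension is a smooth local isometry.

\begin{prop}\label{fixed}
Let $f$ be a distance-preserving map from a ball about $X$ into $QF(S)$ which fixes every Fuchsian point of the ball. Then $f$ agrees with the identity or with $\tau$ on a non-empty open subset of $QF(S)-F(S)$.
\end{prop}

\begin{proof}
Since $f(X)=X$, the map $f$ takes the ball into itself, and each iterate $f^k$ satisfies the same hypotheses. We rescale by
$$\delta_\eps(x,y)=(\eps x,\sqrt\eps\,y),\qquad f_\eps=\delta_\eps^{-1}\circ f\circ\delta_\eps,\qquad G_\eps=\eps^{-2}\delta_\eps^*G.$$
Since $\pi\circ\delta_\eps=\eps\pi$, the forms $G_\eps$ converge smoothly on compact sets to $\pi^*\langle\cdot,\cdot\rangle$ as $\eps\to0$. The limit is Riemannian where $y\ne0$.

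Choose concentric Euclidean balls $D_1\subset D_2\subset D_3\subset D_4$ in $V\times V$, with strictly increasing radii, such that $\overline{D_4}$ is disjoint from $\tau(\overline{D_4})$ and $|\pi|<\frac12$ on $\overline{D_4}$. In particular, $|y|$ is bounded below on $D_4$. In what follows $\eps$ is small, and all implied constants are independent of $\eps$, $k$ and $f$.

If $p=(x,y)\in D_4$, then $d(X,\delta_\eps(p))\le\eps$ by (\ref{upper}). Write $f_\eps^k(p)=(x',y')$. Lemma \ref{locate} gives
$$|x'-x|=O(\eps)\qquad\textrm{and}\qquad|y'-y|\,|y'+y|=O(\eps).$$
One of $|y'-y|$ and $|y'+y|$ is at least $|y|$. So $f^k_\eps(p)$ is within $O(\eps)$ of either $p$ or $\tau(p)$.

Fix a small $\eps$. For $k=1$, the same alternative holds throughout the connected set $D_4$. After replacing $f$ by $\tau\circ f$ if necessary, we may assume that it is the first one. We claim that
\begin{equation}\label{close}
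|f_\eps^k(p)-p|=O(\eps)\quad\textrm{for all $p\in D_3$ and $k\ge0$}.
\end{equation}
If this holds for $k$, then $f_\eps^k(p)\in D_4$, so $f_\eps^{k+1}(p)$ is within $O(\eps)$ of $p$. This excludes the second alternative for $k+1$. The first alternative then gives (\ref{close}) for $k+1$, with the same constant.

On $D_4$, each $f_\eps^k$ is a smooth local isometry of $G_\eps$. Let $L(p,p')$ be the initial velocity of the short $G_\eps$-geodesic which goes from $p$ to $p'$ in time one. By the smooth convergence of $G_\eps$, the map $L$ is defined and uniformly Lipschitz on a neighborhood of the diagonal of $\overline{D_3}$ which does not depend on $\eps$. Let $p\in D_2$ and let $v$ be a vector of a fixed small length, so that $v=L(p,p')$ with $p'\in D_3$. Then
$$Df_\eps^k(p)v=L\big(f_\eps^k(p),f_\eps^k(p')\big)=v+O(\eps).$$
So if $\eps$ was chosen small enough, $\|Df^k_\eps-I\|\le\frac12$ on $D_2$ for all $k$.

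The average $A_n=\frac1n\sum_{k=0}^{n-1}f^k_\eps$ satisfies the same derivative bound on the convex set $D_2$. If $p\in D_1$, then $f_\eps(p)\in D_2$, and so
$$\tfrac12|f_\eps(p)-p|\le|A_n(f_\eps(p))-A_n(p)|=\tfrac1n|f_\eps^n(p)-p|.$$
The right side tends to $0$ by (\ref{close}). Hence $f$ is the identity on $\delta_\eps(D_1)$.
\end{proof}

\section{Global and local isometries}\label{proofs}

We can now prove our main result.

\medskip\noindent
{\bf Theorem \ref{main}:} {\em Every isometry of the pressure metric on $QF(S)$ has the form $g$ or $g\circ\tau$ for some $g\in\Mod$.}

\medskip
An isometry preserves the Fuchsian locus because that locus is the singular set of the metric. After composing with a mapping class it fixes the Fuchsian locus pointwise, and then Proposition \ref{fixed} applies. We carry out these steps for local isometries, in order to use them for Theorem \ref{local} as well.

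\begin{lemma}\label{restrict}
Let $U\subset QF(S)$ be open and connected, and let $f:U\to QF(S)$ be a local isometry. Then $f^{-1}(F(S))=U\cap F(S)$, and $f$ restricts to a smooth local isometry of the Weil--Petersson metric on $U\cap F(S)$. If $f$ fixes a non-empty open subset of $U\cap F(S)$ pointwise, then $f$ is the restriction of the identity or of $\tau$.
\end{lemma}

\begin{proof}
The map $f$ is continuous and locally injective, so it is a local homeomorphism by invariance of domain. Theorem \ref{singular} then gives $f^{-1}(F(S))=U\cap F(S)$. By (\ref{lengths}), $f$ preserves the $d_F$-lengths of paths in $U\cap F(S)$, so it preserves $d_F$ locally. By the theorem of Myers and Steenrod, $f$ is a smooth Riemannian local isometry on $U\cap F(S)$, and also on $U-F(S)$.

Under the last hypothesis, Proposition \ref{fixed} shows that $f$ agrees with the identity or $\tau$ on a non-empty open subset of $U-F(S)$. The set $U-F(S)$ is connected, since $F(S)$ has codimension at least two. Two Riemannian local isometries of a connected manifold which agree on an open set are equal. So $f$ agrees with the identity or $\tau$ on $U-F(S)$, and hence on $U$ by continuity.
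\end{proof}

\noindent
{\em Proof of Theorem \ref{main}:}
By Lemma \ref{restrict}, an isometry $f$ restricts to a bijective Weil--Petersson isometry of $F(S)$. Masur and Wolf \cite[Thm. A]{MW} proved that such an isometry is induced by some $g\in\Mod$. Applying Lemma \ref{restrict} to $g^{-1}\circ f$ shows that $f=g$ or $f=g\circ\tau$.
\qed

\medskip
For Theorem \ref{local} we need a local form of the theorem of Masur and Wolf. It follows from two results of Wolpert. First, the Weil--Petersson exponential map at any point is a homeomorphism from its domain onto $F(S)$ \cite[Sec. 5]{Wol87}. It is an analytic diffeomorphism, since the metric is analytic and negatively curved. Second, a surface with a short simple closed geodesic of length $\ell$ has a holomorphic sectional curvature equal to $-3/(\pi\ell)+O(\ell)$ \cite[Cor. 16]{Wol12}.

\begin{lemma}\label{wp}
A local isometry of the Weil--Petersson metric, defined near $X\in F(S)$, agrees near $X$ with an element of $\Mod$.
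\end{lemma}

\begin{proof}
Let $X'$ be the image of $X$, let $A$ be the derivative at $X$, and let $\Omega:F(S)\to\R$ be the squared norm of the curvature tensor. By Mumford's compactness theorem, geodesics which start at surfaces with systole bounded below can be continued for a definite time. So along a geodesic which ceases to exist in finite time, the systole tends to $0$ and $\Omega$ tends to $\infty$.

For each $v\in T_XF(S)$, the analytic functions $\Omega(\exp_X(tv))$ and $\Omega(\exp_{X'}(tAv))$ agree for small $t$, and hence as long as both are defined. It follows that the two geodesics exist for the same time. Thus $A$ takes the domain of $\exp_X$ onto the domain of $\exp_{X'}$, and $\exp_{X'}\circ A\circ\exp_X^{-1}$ is an analytic diffeomorphism of $F(S)$. It extends the given local isometry, so it preserves the metric everywhere by analyticity. By \cite[Thm. A]{MW}, it is induced by an element of $\Mod$.
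\end{proof}

\noindent
{\em Proof of Theorem \ref{local}:}
Choose $X\in U\cap F(S)$. By Lemmas \ref{restrict} and \ref{wp}, there is $g\in\Mod$ such that $g^{-1}\circ f$ fixes a neighborhood of $X$ in $F(S)$ pointwise. By Lemma \ref{restrict}, $g^{-1}\circ f$ is the restriction of the identity or of $\tau$.
\qed

\medskip\noindent
{\bf Remark:} We do not know whether Theorem \ref{local} holds for open sets which are disjoint from $F(S)$.

\section{Anti-de Sitter manifolds}\label{adssection}

We identify $F(S)$ with the diagonal of $GH(S)=F(S)\times F(S)$, which is the fixed set of $\tau$. The length functions restrict to the usual ones there, so the pressure form restricts to the same multiple of the Weil--Petersson metric as before. The functions $\frac12(r_Y+r_{Y'})$ provide local analytic families of positive H\"older functions with periods $\ell_\gamma(Y,Y')$.

The degenerate locus of this pressure form was described by Tamburelli \cite{Tam}. We include a short proof of the fact we need.

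\begin{lemma}\label{adsdefinite}
The pressure form of $GH(S)$ is positive definite off the diagonal.
\end{lemma}

\begin{proof}
Let $(v,v')$ be a null vector at $(Y,Y')$, where $Y\neq Y'$. By fact (2) of Section \ref{unfold}, there is a constant $c$ such that
$$d\ell_\gamma(v)+d\ell_\gamma(v')=c\big(\ell_\gamma(Y)+\ell_\gamma(Y')\big)$$
for all $\gamma$. Suppose that $\ell_\alpha(Y)<\ell_\alpha(Y')$, and that $\beta$ does not commute with $\alpha$. Take $\gamma=\alpha^k\beta$ and use (\ref{twist}) at both $Y$ and $Y'$. The terms linear in $k$ cancel, leaving
$$0={\rm const}+e^{-k\ell_\alpha(Y)}\big(-k\,\theta(Y)\,d\ell_\alpha(v)+O(1)\big).$$
Hence $d\ell_\alpha(v)=0$.

Since $Y\ne Y'$, there exists $\alpha$ with $\ell_\alpha(Y)<\ell_\alpha(Y')$, by Thurston \cite[Thm. 3.1]{Thu}. Given $\beta$ which does not commute with $\alpha$, choose $j>0$ such that $j\ell_\alpha+\ell_\beta$ is smaller at $Y$ than at $Y'$. By (\ref{sum}), $\alpha^{jk}\beta^k$ is shorter on $Y$ than on $Y'$ for large $k$, so its length has derivative zero along $v$. Using (\ref{sum}) again gives $j\,d\ell_\alpha(v)+d\ell_\beta(v)=0$. Thus every $d\ell_\beta$ vanishes on $v$, and $v=0$. By symmetry, $v'=0$.
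\end{proof}

\noindent
{\em Proof of Theorem \ref{ads}:}
Near a point $X$ of the diagonal, use the chart
$$(x,y)\longmapsto\big(\exp_X(x+y),\exp_X(x-y)\big),$$
where $\exp_X$ is the Weil--Petersson exponential map. Again the diagonal is $\{y=0\}$ and $\tau(x,y)=(x,-y)$. In place of (\ref{CR}) we have
$$\ell_\gamma(0,y)=\ell_\gamma(X)+\tfrac12\Hess\ell_\gamma(y\cdot y)+O(|y|^4).$$
So the Hessian term in (\ref{periods}) changes sign. Lemma \ref{norelation} still applies, and Proposition \ref{unfolding} holds with the same proof. The right sides of the formulas in Lemmas \ref{formula} and \ref{vanish} change sign, which does not affect Proposition \ref{key}.

Sections \ref{rigidity} and \ref{proofs} use only Propositions \ref{unfolding} and \ref{key}, the isometric actions of $\tau$ and $\Mod$, the Weil--Petersson geometry of $F(S)$, the fact that $F(S)$ has codimension at least two, and the positivity of $G$ off $F(S)$. The last of these is supplied by Lemma \ref{adsdefinite}. Hence the proofs of Theorems \ref{main}, \ref{singular} and \ref{local} apply to $GH(S)$.
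\qed

\end{document}
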